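# Quantum connections of quiver varieties and Euler integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equivariant quantum connection of every Nakajima quiver variety is of geometric origin at all rational values of the equivariant parameters.

For generic values, we find it as a subquotient of the twisted cohomology of an explicit family of toric arrangements, so that all its solutions are Euler integrals. This establishes, for arbitrary quivers, the motivic property predicted by Etingof and Varchenko.

## 1 Introduction

### 1.1 Overview

**1.1.1.** A flat algebraic connection is *of geometric origin* if, over a dense open set, each of its composition factors is a direct summand of the Gauss–Manin connection of a smooth projective family, see [An]. Mirror symmetry suggests that the quantum connection of a variety with trivial canonical class has this property. To prove it, one has to produce the family. We do so here for all Nakajima varieties.

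**1.1.2.** Fix a finite quiver with vertex set $I$, possibly with loops and multiple edges, and vector spaces $V_i\neq0$ and $W_i$ of dimensions $v_i$ and $w_i$. Put
$$
G=\prod_i GL(V_i),\qquad N=\bigoplus_{i\to j}\operatorname{Hom}(V_i,V_j)\oplus\bigoplus_i\operatorname{Hom}(W_i,V_i),\qquad R=T^*N .
$$
Let $\mathsf T$ be the torus that scales each edge, each coordinate line of each $W_i$, and the cotangent fibers. It contains the dilations of $R$. We write weights additively, so that each weight $\chi$ of $G\times\mathsf T$ in $N$ has a partner $-\chi-\hbar$ in $R$.

The Nakajima variety is
$$
X=\mathcal M(v,w)=\mu^{-1}(0)/\!/_\theta\, G,
$$
where $\mu$ is the moment map. We assume that $X$ is nonempty, that $\bigotimes(\det V_i)^{\theta_i}$ is the ample bundle, and that
$$
\theta\cdot v''\neq0\quad\text{for all nonzero } v''\in\mathbb N^I \text{ with } v''\le v. \tag{1}
$$
Every chamber of stability conditions contains such a $\theta\in\mathbb Z^I$.

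**1.1.3.** We count a curve of degree $d=(\deg V_i)$ with the weight $(-1)^{\deg\det N}z^d$. This gives the modified quantum product $*$ of Maulik and Okounkov. For $\lambda\in\mathbb C^I$, we also write $\lambda$ for the class $\sum\lambda_ic_1(V_i)$, and we put $\partial_\lambda=\sum\lambda_iz_i\,\partial/\partial z_i$. By [MO, Theorem 10.2.1],
$$
\lambda*\;=\;\lambda\cup\;+\;\hbar\sum_\beta(\lambda\cdot\beta)\,\frac{z^\beta}{1-z^\beta}\,L_\beta . \tag{2}
$$
The sum is over finitely many $\beta\in\mathbb Z^I$ with $\theta\cdot\beta>0$. The operators $L_\beta$ act on $H^\bullet_{\mathsf T}(X,\mathbb Q)$ and preserve the degree.

For $s\in\operatorname{Lie}\mathsf T$, let $H_s$ be the specialization of $H^\bullet_{\mathsf T}(X)$ at $s$. The *quantum connection*
$$
\nabla_\lambda(s)=\partial_\lambda+\lambda*
$$
is a flat connection with fiber $H_s$ and regular singularities on
$$
\mathsf Z=\{z\in(\mathbb C^\times)^I:\ z^\beta\ne1\text{ for all }\beta\text{ in (2)}\}.
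$$
We call $s$ *rational* if its coordinates in an integral basis are rational, and *generic* if they are algebraically independent over $\mathbb Q$.

**1.1.4.** Etingof and Varchenko [EV1] observed that equivariant quantum connections behave like Gauss–Manin connections with coefficients in a multivalued function $\prod F_j^{s_j}$. In particular, they are generically invariant under integral shifts of $s$. They called regular pencils with this property quasi-motivic, and conjectured that such pencils are built from subquotients of actual twisted Gauss–Manin connections. They also proved global nilpotence at rational parameters [EV2], so that the Bombieri–Dwork conjecture predicts geometric origin there.

Euler integrals are known in the following cases:

- hypertoric varieties [MS];
- ADE surfaces [BMS];
- varieties whose quantum connection can be identified with a Knizhnik–Zamolodchikov connection, so that [SV] applies. These include quiver varieties of finite type A and resolved slices in affine Grassmannians [TV, Da, SmV].

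To our knowledge, the question has remained open for a general quiver, and even for general dimension vectors in finite types D and E.

**1.1.5.** Let $T_G\subset G$ be the diagonal torus, with Weyl group $W_G$, rank $n=\sum v_i$, and coordinates $x=(x_{i,k})$ on its Lie algebra. Our family and our multivalued function are
$$
\check X=\Big\{(z,y)\in\mathsf Z\times(\mathbb C\setminus\{0,1\})^E:\ z_i\prod_{e\in E}y_e^{\nu_{e,i,k}}=1\ \text{ for all }i,k\Big\}\xrightarrow{\ \pi\ }\mathsf Z, \tag{3}
$$
$$
\Phi_s=\prod_\beta(1-z^\beta)^{k_\beta\hbar}\ \prod_{e\in E_N}y_e^{\,s_e+\hbar}(1-y_e)^{-\hbar}\ \prod_{e\in E_G}(1-y_e)^{\hbar}, \tag{4}
$$
where

- $E_N$ indexes, with multiplicity, the weights $\nu_e(x)+s_e$ of $T_G\times\mathsf T$ in $N$ for which $\nu_e\ne0$;
- $E_G$ indexes the roots $\nu_e(x)$ of $G$, and $E=E_N\sqcup E_G$;
- $\nu_{e,i,k}$ is the coefficient of $x_{i,k}$ in $\nu_e$;
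- the $k_\beta$ are rational numbers, independent of $s$, defined in Section 2.3.1. They only contribute a twist of rank one.

Since $G$ acts freely on stable points, the $\nu_e$ generate the weight lattice. Hence $\pi$ is smooth and affine, and its fibers are complements of toric arrangements of dimension $r=|E|-n$. Let $\mathcal H(s)$ be the $r$-th relative de Rham cohomology of $\pi$ for the differential $d+d\log\Phi_s$, with its Gauss–Manin connection.

**1.1.6.** Theorem 1 in Section 2.4 states that $\nabla(s)$ is a subquotient of $\mathcal H(s)$ for generic $s$, and that its composition factors occur in $\mathcal H(s)$ for *every* $s$. Geometric origin at rational $s$ follows. There is no hypothesis on the quiver or on the fixed locus of $\mathsf T$.

In Section 3 we deduce that the composition factors carry variations of Hodge structure at rational $s$, and we give a sufficient condition for the monodromy to be unitary. We do not compute the Hodge numbers in general. Nor do we treat the conjecture of [EV1] for pencils that do not come from quivers.

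### 1.2 Insertions and beta integrals

**1.2.1.** The starting point is the idea of Aganagic and Okounkov [AO]. A fundamental solution of the quantum connection counts curves with a *relative* insertion, which is a class on $X$. A *descendent* insertion is a symmetric function of $x$, and quasimap counts with such insertions are multiple hypergeometric series. In [AO], every relative insertion in K-theory is converted into a descendent one. This is done by enlarging the framing, applying a stable envelope, and excluding quantum corrections by a bound on weights.

For our problem it matters that this reaches all relative insertions. The usual $I$-function only sees the subconnection generated by $1\in H_s$, and nothing guarantees that this is the whole connection.

**1.2.2.** We need a version of the conversion for stable maps and in cohomology, and we can afford coefficients that are rational in $z$. It is proved in Sections 2.2 and 2.3.

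The coefficients of the resulting series are products of ratios of Pochhammer symbols, one for each $e\in E$. Each ratio is a normalized beta integral in a variable $y_e$, and summation over the degree imposes the equations (3). In Section 2.1 we turn this into an algebraic map out of twisted cohomology. No contours or convergence estimates are needed.

### 1.3 Acknowledgments

**1.3.1.** The strategy is taken from [AO]. The variant used here, with polynomial descendents and a large auxiliary framing that is later sent to infinity, is a cohomological form of Smirnov's argument [Sm]. That argument rests on Okounkov's large framing vanishing [Ok].

**1.3.2.** The dictionary between Mellin transforms and twisted cohomology is classical, see [LS]. Mirrors with one variable for each weight go back to Givental and to Hori and Vafa [HV], and extra variables for the roots appear in the proposal of Gu and Sharpe [GS]. For abelian $G$, the family (3) is that of McBreen and Shenfeld [MS]. The computation in the Appendix is an instance of abelianization for quasimaps, see [We].

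## 2 Main result

### 2.1 Hypergeometric series from twisted cohomology

**2.1.1.** Through Section 2.4.2, the parameter $s$ is generic and $H=H_s$. A cocharacter $d=(d_{i,k})\in\mathbb Z^n$ has degree $|d|=(\sum_kd_{i,k})\in\mathbb Z^I$. Its pairing with a weight $\rho$ is denoted by $\rho(d)$. We identify $\lambda\in\mathbb C^I$ with the linear form $\sum\lambda_ix_{i,k}$, and write $(c)_k=\Gamma(c+k)/\Gamma(c)$ for $k\in\mathbb Z$.

By a *series* we mean a sum $\sum_{c\in\mathbb Z^I}a_cz^c$ that has finitely many terms in each half-space $\theta\cdot c\le C$. Scalar series form a domain. Its field of fractions $\mathbb F$ contains $\mathbb C(z)$. The symbol $O(z)$ stands for terms with $\theta\cdot c>0$.

**2.1.2.** Put
$$
(a_e,b_e)=\begin{cases}(s_e+\hbar,\ 1-\hbar),&e\in E_N,\\ (1,\ \hbar-1),&e\in E_G,\end{cases}
\qquad
\Phi^\circ=\prod_ey_e^{a_e}(1-y_e)^{b_e-1}.
$$
Up to an invertible regular function, $\Phi^\circ$ is (4) without its first product. Let $\mathcal H^\circ$ be the corresponding twisted cohomology over $\mathbb C(z)$.

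To describe it, let $\mathcal A=\mathbb C[y_e^{\pm1},(1-y_e)^{-1}]$ and $p^d=\prod_ey_e^{\nu_e(d)}$. For $\xi\in\mathbb C^E$, put
$$
D_\xi=(\Phi^\circ)^{-1}\circ\sum_e\xi_e\,y_e\frac{\partial}{\partial y_e}\circ\Phi^\circ,\qquad \nu_\xi=\sum_e\xi_e\nu_e .
$$
The vector field with components $\xi$ is tangent to the fibers of $\pi$ exactly when $\nu_\xi=0$. Trivialize relative top forms by a translation invariant one. Then $\mathcal H^\circ$ is the quotient of $\mathbb C(z)\otimes\mathcal A$ by the span of the elements
$$
(p^d-z^{-|d|})\,\phi\qquad\text{and}\qquad D_\xi\phi\quad(\nu_\xi=0), \tag{5}
$$
for $\phi\in\mathcal A$. The Gauss–Manin connection is $\partial_\lambda-D_\xi$, for any $\xi$ with $\nu_\xi=\lambda$.

**2.1.3.** The normalized beta integral is the linear map $\mathsf B:\mathcal A\to\mathbb C(x)$ given by
$$
\mathsf B\Big(\prod_ey_e^{k_e}(1-y_e)^{l_e}\Big)=\prod_e\frac{(\nu_e(x)+a_e)_{k_e}\,(b_e)_{l_e}}{(\nu_e(x)+a_e+b_e)_{k_e+l_e}} . \tag{6}
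$$
It is well defined, because $b_e\notin\mathbb Z$ and the right side respects the relations $y_e+(1-y_e)=1$. It satisfies
$$
\mathsf B(D_\xi\phi)=-\nu_\xi(x)\,\mathsf B(\phi),\qquad \mathsf B(p^d\phi)(x)=A_d(x)\,\mathsf B(\phi)(x+d), \tag{7}
$$
where
$$
A_d=\prod_{\chi}\frac{(\chi+\hbar)_{\chi(d)}}{(\chi+1)_{\chi(d)}}\ \prod_{\alpha}\frac{(\alpha+1)_{\alpha(d)}}{(\alpha+\hbar)_{\alpha(d)}} . \tag{8}
$$
Here and below, $\chi$ runs over the weights of $N$ and $\alpha$ over the roots of $G$.

The second identity in (7) follows from $(c)_{j+k}=(c)_j(c+j)_k$. For the first, it suffices to take one variable. Then
$$
D\big(y^k(1-y)^l\big)=(a+k)\,y^k(1-y)^l-(b+l-1)\,y^{k+1}(1-y)^{l-1},
$$
and $\mathsf B$ sends this to $\mathsf B(y^k(1-y)^l)$ times $(a+k)-(\nu+a+k)=-\nu$.

Since the $\nu_\xi$ exhaust the linear forms, every $f\in\mathbb C[x]$ equals $\mathsf B(\phi_f)$ for some $\phi_f\in\mathcal A$.

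**2.1.4.** Consider the quotients
$$
Y=R/\!/_\theta\, G\supset X,\qquad Y^{\rm ab}=R/\!/_\theta\, T_G .
$$
Each nonzero $T_G$-weight of $R$ is, up to sign, a coordinate or a difference of two coordinates. A proper subspace spanned by such weights is annihilated by a nonzero vector with entries $0$ and $1$. By (1), it does not contain $\theta$. Thus $Y^{\rm ab}$ is a smooth toric variety. Condition (1) also makes $Y$ smooth. Both have compact $\mathsf T$-fixed loci, so integrals over them are defined by localization.

Let $H^{\rm ab}$ be the specialization of $H^\bullet_{\mathsf T}(Y^{\rm ab})$ at $s$. Let $\mathcal O$ be obtained from $\mathbb C[x]$ by inverting all $\rho+j$, where $\rho$ is a weight of $T_G\times\mathsf T$ and $j$ is a nonzero integer. The eigenvalues of $\rho$ in $H^{\rm ab}$ are integral combinations of the coordinates of $s$. Hence $\mathbb C[x]\to H^{\rm ab}$ extends to $\mathcal O$.

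**Definition 1.** With $\delta=\prod_\alpha\alpha(\alpha+\hbar)$, put
$$
\ell(\phi)=\sum_{d\in\mathbb Z^n}z^{|d|}\,\delta\cdot\mathsf B(p^d\phi),\qquad\phi\in\mathcal A .
$$

**Proposition 1.** *This is a well-defined series with coefficients in $H^{\rm ab}$. It induces a $\mathbb C(z)$-linear map*
$$
\ell:\mathcal H^\circ\to H^{\rm ab}\otimes\mathbb F
$$
*that takes the Gauss–Manin connection to $\partial_\lambda+\lambda\cup$.*

*Proof.* Let $\phi$ be a monomial as in (6). The denominators in the factor belonging to a weight $\chi$ are $\chi+\hbar-j$ and $\chi+j$ with $j\ge1$. They are units in $\mathcal O$. In the factor belonging to a root $\alpha$, the only possible nonunit denominators are $\alpha$ and $\alpha+\hbar$. Each occurs at most once, and is cancelled by $\delta$. So every term of $\ell(\phi)$ lies in $\mathcal O$.

Up to a constant, the factor of $\mathsf B(p^d\phi)$ belonging to $\chi$ is
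$$
(\chi+\hbar)_{k+\chi(d)}\big/(\chi+1)_{k+l+\chi(d)} .
$$
There is a constant $C$, depending on $\phi$, such that this is divisible by $\chi+\hbar$ when $\chi(d)>C$, and by $\chi$ when $\chi(d)<-C$. Thus the $d$-th term is divisible by the product of the weights $\rho$ of $R$ with $\rho(d)<-C$.

This product vanishes in $H^{\rm ab}$ unless the corresponding coordinates have a common zero on $Y^{\rm ab}$. A common zero exists only if $\theta$ lies in the cone spanned by the remaining weights. In that case, since $\theta$ lies in no proper subspace spanned by weights,
$$
\theta=\sum_{j=1}^nc_j\rho_j,\qquad c_j>0,\quad \rho_j(d)\ge-C,
$$
for one of finitely many bases $\rho_1,\dots,\rho_n$. An upper bound on $\theta(d)$ now bounds every $\rho_j(d)$ and leaves finitely many $d$. Hence $\ell(\phi)$ is a series.

Shifting the index of summation gives $\ell(p^d\phi)=z^{-|d|}\ell(\phi)$. By (7),
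$$
\ell(D_\xi\phi)=-\sum_dz^{|d|}\,\nu_\xi(x+d)\,\delta\cdot\mathsf B(p^d\phi).
$$
This vanishes if $\nu_\xi=0$, so $\ell$ kills (5). If $\nu_\xi=\lambda$, it equals $-(\partial_\lambda+\lambda\cup)\,\ell(\phi)$. ∎

**2.1.5.** We record that
$$
\ell(\phi_f)=\sum_dz^{|d|}\,\delta\,A_d\,f(x+d). \tag{9}
$$
For $g\in\mathbb C[x]^{W_G}$ and $\gamma\in H^{\rm ab}$, we abbreviate
$$
\langle g,\gamma\rangle=\frac{(-\hbar)^n}{|W_G|}\int_{Y^{\rm ab}}g\,\gamma .
$$

### 2.2 Descendents at large framing

**2.2.1.** McGerty and Nevins [MN] proved that $\mathbb Q[x]^{W_G}\to H^\bullet(X,\mathbb Q)$ is onto. Fix homogeneous polynomials $f_1,\dots,f_b$ that map to a basis. By the Leray–Hirsch theorem, they give a basis of $H_s$ for every $s$. Fix an integer
$$
m\ge\max_j\deg f_j+\dim G+2 . \tag{10}
$$

Add a framing space $W_i'=\mathbb C^m$ at every vertex, and let $\mathsf U=\mathbb C^\times$ scale all of these with weight $u$. Primes will mark the objects attached to the enlarged framing. In particular, $X'=\mathcal M(v,w+w')$ with $w'=(m,\dots,m)$, and
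$$
(X')^{\mathsf U}=\bigsqcup_{v''\le v}\mathcal M(v-v'',w)\times\mathcal M(v'',w'). \tag{11}
$$
The component $v''=0$ is $X$. It has codimension $2mn$.

**2.2.2.** Let $\mathbb C^\times$ act on $\mathbb P^1$ with tangent weight $\epsilon$ at $0$. Consider the fixed quasimaps $\mathbb P^1\dashrightarrow X'$ that are nonsingular at $\infty$ [CKM]. They form loci $F_d$, indexed by cocharacters $d$ modulo $W_G$. The vertex with descendent $f\in\mathbb Q[x]^{W_G}$ is
$$
V'_f=\sum_d\pm z^{|d|}\operatorname{ev}_{\infty,*}\frac{f(x+d\epsilon)\cap[F_d]^{\rm vir}}{e(N^{\rm vir})},
$$
with the sign of Section 1.1.3 for $X'$. The following lemma is proved in the Appendix.

**Lemma 1.**

(i) *The scheme $(\mu')^{-1}(0)$ is a reduced and irreducible complete intersection.*

(ii) *For $f=1$ and for $f=f_j$, we have $V'_f=f|_{X'}+O(\epsilon^{-2})$ as $\epsilon\to\infty$.*

(iii) *At $\epsilon=1$, for all $g\in\mathbb C[x]^{W_G}$,*
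$$
\int_Xg\;V'_f\big|_X=\Big\langle g,\ \sum_{d\in\mathbb Z^n}z^{|d|}\,\delta\,A_d\,f(x+d)\prod_{i,k}\Big(\frac{(x_{i,k}-u+\hbar)_{d_{i,k}}}{(x_{i,k}-u+1)_{d_{i,k}}}\Big)^{m}\Big\rangle .
$$

**2.2.3.** The relative insertion is encoded by the Gromov–Witten operator
$$
S'(\epsilon)\gamma=\gamma+\sum_{c\neq0}\pm z^c\operatorname{ev}_{1,*}\Big(\frac{\operatorname{ev}_2^*\gamma}{\epsilon-\psi_1}\cap[\overline M_{0,2}(X',c)]^{\rm vir}\Big).
$$
Its coefficients are homogeneous rational functions of the equivariant parameters. It has the standard properties
$$
(\epsilon\,\partial_\lambda+\lambda\cup)\,S'=S'\circ(\lambda*),\qquad S'(\epsilon)^{-1}=S'(-\epsilon)^{\rm t}, \tag{12}
$$
where the transpose is taken for the Poincaré pairing.

**Proposition 2.** *For $f=f_j$, we have $V'_f=S'(f|_{X'})$.*

*Proof.* Zhou's wall-crossing theorem [Zh] applies to a smooth GIT quotient, without strictly semistable points, of an affine local complete intersection. For genus zero and at least two markings, it says that the $0^+$-stable quasimap invariants are the Gromov–Witten invariants with additional insertions of $[\epsilon I-\epsilon]_+$ at $\epsilon=-\psi$. Here $I$ is the small $I$-function and $[\,\cdot\,]_+$ is the polynomial part in $\epsilon$. The theorem holds equivariantly, since its master space carries the action of any torus commuting with $G$.

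In our case $I=V'_1$, and $[\epsilon I-\epsilon]_+=0$ by Lemma 1. So $S'$ may be computed with two-pointed quasimaps in place of stable maps.

Now take quasimaps from $\mathbb P^1$ relative to $\infty$. Insert $f$ at $0$ and push forward along the relative evaluation map. This map is proper, so the resulting series $\hat f$ has coefficients that are polynomial in $\epsilon$. A fixed relative quasimap consists of a point of some $F_d$ and, possibly, a two-pointed quasimap attached at $\infty$. Smoothing the node has weight $-\epsilon-\psi$. Localization therefore gives, as in [CK, Section 5] and [Ok, Section 7],
$$
\hat f=S'(-\epsilon)^{\rm t}\,V'_f=(S')^{-1}V'_f .
$$
The right side is $f|_{X'}+O(\epsilon^{-1})$ by Lemma 1(ii). Being polynomial in $\epsilon$, it equals $f|_{X'}$. ∎

From now on $\epsilon=1$, and $u$ remains an indeterminate.

### 2.3 Removing the auxiliary framing

**2.3.1.** Write the cohomology of (11), specialized at $s$, as $H\oplus H^\perp$, where $H^\perp$ collects the components with $v''\ne0$. We number the two summands $0$ and $1$. Choose either chamber for $\mathsf U$. The stable envelope $\operatorname{Stab}$ identifies $(H\oplus H^\perp)\otimes\mathbb C(u)$ with the localized cohomology of $X'$. We use two facts about it.

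The first is part of its definition [MO, Theorem 3.3.4]. For $\gamma\in H$, the restriction $\operatorname{Stab}(\gamma)|_X$ is $\gamma$ times a class of the form $\pm u^{mn}+O(u^{mn-1})$. For $\gamma\in H^\perp$, it has degree less than $mn$ in $u$.

The second is that
$$
\operatorname{Stab}^{-1}\circ(\lambda*)\circ\operatorname{Stab}=u\,(\lambda\cdot v'')+\begin{pmatrix}Q_{00}&Q_{01}\\Q_{10}&Q_{11}\end{pmatrix}, \tag{13}
$$
where the blocks $Q_{ij}$ are linear in $\lambda$, rational in $z$, and independent of $u$. Moreover,
$$
Q_{00}=\lambda*_X\;+\;\hbar\sum_\beta k_\beta\,(\lambda\cdot\beta)\frac{z^\beta}{1-z^\beta},\qquad k_\beta\in\mathbb Q . \tag{14}
$$
Here and in (2), we let $\beta$ range over all vectors with $0<\pm\beta\le v$ and $\theta\cdot\beta>0$.

Indeed, by [MO, Theorem 10.2.1], the operator $L_\beta$ is, up to a sign and a scalar summand, the Casimir operator $\sum e_\eta e_{-\eta}$ of the Maulik–Okounkov Lie algebra, for $\eta=\pm\beta>0$. Conjugation by $\operatorname{Stab}$ takes $e_{\pm\eta}$ to $e_{\pm\eta}\otimes1+1\otimes e_{\pm\eta}$, and $e_{-\eta}$ kills the cohomology of $\mathcal M(0,w')$. By [MO, Theorem 10.1.1], it takes $\lambda\cup$ to multiplication by the restriction of $\lambda$ to (11), plus $u$-independent terms that change $v''$. This gives (13) and (14).

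Finally, $k_\beta$ is a scalar equal to the difference of two Steinberg correspondences on $X$ [MO, Chapters 4 and 7]. These preserve $H^0_{\mathsf T}(X,\mathbb Q)=\mathbb Q$, so $k_\beta$ is a rational number.

**2.3.2.** We can now convert insertions on $X$ itself.

**Proposition 3.** *There is a series $\Psi=1+O(z)$ with coefficients in $\operatorname{End}H$ such that*
$$
(\partial_\lambda+\lambda\cup)\,\Psi=\Psi\,Q_{00}, \tag{15}
$$
*and there is a basis $h_1,\dots,h_b$ of $H\otimes\mathbb C(z)$ such that*
$$
\int_Xg\;\Psi h_j=\langle g,\ell(\phi_{f_j})\rangle\qquad\text{for all }g\in\mathbb C[x]^{W_G}. \tag{16}
$$

The proof occupies the next three paragraphs. All estimates are for $u\to\infty$, and are applied to each coefficient of a series in $z$.

**2.3.3.** Consider the operator
$$
\Psi':\gamma\mapsto\pm u^{-mn}\,\big(S'\operatorname{Stab}\gamma\big)\big|_X
$$
from $H\oplus H^\perp$ to $H$. By the first fact above, for the right choice of sign it has the block form
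$$
\Psi'=(\Psi_0,\ \Psi_0K).
$$
The constant term of $\Psi_0$ is multiplication by a class $1+O(u^{-1})$, and the constant term of $K$ is $O(u^{-1})$.

Equations (12) and (13) give
$$
(\partial_\lambda+\lambda\cup)\,\Psi_0=\Psi_0\,(Q_{00}+KQ_{10}), \tag{17}
$$
$$
u\,K\Lambda=\partial_\lambda K-Q_{01}-KQ_{11}+Q_{00}K+KQ_{10}K, \tag{18}
$$
where $\Lambda$ is the operator $\lambda\cdot v''$ on $H^\perp$. Take $\lambda=\theta$. Then $\Lambda$ is invertible by (1).

We claim that each coefficient $K_c$ of $K=\sum K_cz^c$ is $O(u^{-1})$. Assume this for all smaller values of $\theta\cdot c$. Then (18) equates $uK_c\Lambda$ with an affine function of $K_c$ whose coefficients are $O(1)$, and the claim follows for $K_c$.

We may therefore expand
$$
K=\sum_{j\ge1}K^{(j)}(z)\,u^{-j}.
$$
Equation (18) gives $K^{(1)}=-Q_{01}\Lambda^{-1}$. It expresses each further $K^{(j)}$ as a polynomial in $\Lambda^{-1}$, the blocks of $Q$, the earlier $K^{(i)}$, and their derivatives. Thus **every $K^{(j)}$ is a rational function of $z$**.

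**2.3.4.** The constant term of $\Psi_0$ commutes with $\theta\cup$. So (17) shows that, for $\lambda=\theta$, the constant term of $Q_{00}+KQ_{10}$ is $\theta\cup$.

The same equation determines the coefficient of $z^c$ in $\Psi_0$ from the earlier ones, by inverting the operator
$$
\theta\cdot c+\operatorname{ad}(\theta\cup).
$$
This operator does not involve $u$, and it is invertible because $s$ is generic. Hence $\Psi_0=\Psi+O(u^{-1})$ for a series $\Psi=1+O(z)$. The limit of (17), for arbitrary $\lambda$, is (15).

**2.3.5.** Let $f=f_j$, and write
$$
\pm u^{mn}\operatorname{Stab}^{-1}(f|_{X'})=(\gamma_0,\gamma_1).
$$
This vector is rational in $u$ and independent of $z$. Proposition 2 says that
$$
\Psi_0^{-1}\big(V'_f|_X\big)=\gamma_0+K\gamma_1 . \tag{19}
$$

The last product in Lemma 1(iii) is $1+O(u^{-1})$. The Poincaré pairing on $H$ is nondegenerate, and the classes $g$ span $H$. So $V'_f|_X$ has a limit $V_f=f|_X+O(z)$, and by (9),
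$$
\int_Xg\,V_f=\langle g,\ell(\phi_f)\rangle .
$$

Put $h_j=\Psi^{-1}V_{f_j}$, so that (16) holds. By (19), $h_j$ is the coefficient of $u^0$ in $\gamma_0+K\gamma_1$. This involves finitely many $K^{(i)}$, so $h_j$ is rational in $z$. Since $h_j=f_j|_X+O(z)$, the $h_j$ form a basis. This proves Proposition 3. ∎

### 2.4 Comparison with the Gauss–Manin connection

**2.4.1.** By resolution of singularities, there is a dense open set $\mathsf Z^\circ\subset\mathsf Z$ over which $\check X$ is the complement of a relative normal crossing divisor in a smooth projective family. Deligne's comparison and regularity theorems [D1, II.6 and II.7] apply there for all $s$ at once. They say that $\mathcal H(s)$ is a regular connection on $\mathsf Z^\circ$, with monodromy representation
$$
\sigma_s=H^r\big(\pi^{-1}(z_0),\mathcal L_s\big).
$$
Here $z_0$ is a base point and $\mathcal L_s$ is the local system of flat sections of $d+d\log\Phi_s$.

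**Theorem 1.** *Let $X$ be any Nakajima variety. Over $\mathsf Z^\circ$:*

(a) *for generic $s$, the connection $\nabla(s)$ is a subquotient of $\mathcal H(s)$;*

(b) *for every $s$, each composition factor of $\nabla(s)$ is a composition factor of $\mathcal H(s)$;*

(c) *for every rational $s$, the connection $\nabla(s)$ is of geometric origin, and the smooth projective families can be defined over $\overline{\mathbb Q}$.*

We prove the three parts in turn.

**2.4.2.** *Proof of (a).* Let $\mathbb V$ be the space of $\mathbb C$-linear maps $\varphi:\mathbb C[x]^{W_G}\to\mathbb F$. Give it the connection
$$
(\nabla_\lambda\varphi)(g)=\partial_\lambda\varphi(g)+\varphi(\lambda g).
$$
Consider the $\mathbb C(z)$-linear maps
$$
\mathcal H^\circ\xrightarrow{\ j_1\ }\mathbb V\xleftarrow{\ j_2\ }H\otimes\mathbb C(z),\qquad
j_1(\phi)(g)=\langle g,\ell(\phi)\rangle,\quad j_2(h)(g)=\int_Xg\,\Psi h .
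$$
The map $j_1$ is horizontal by Proposition 1. The map $j_2$ is horizontal for $\partial_\lambda+Q_{00}$ by (15). It is injective, because $\Psi$ is invertible, the classes $g$ span $H$, and the pairing is nondegenerate.

By (16), the image of $j_2$ lies in the image of $j_1$. Therefore
$$
\big(H\otimes\mathbb C(z),\ \partial_\lambda+Q_{00}\big)\;\cong\;j_1^{-1}(\operatorname{im}j_2)\big/\ker j_1 .
$$
Twist both sides by $d+d\log\prod(1-z^\beta)^{k_\beta\hbar}$. This cancels the scalar in (14) and turns $\mathcal H^\circ$ into $\mathcal H(s)$.

We have proved (a) over $\mathbb C(z)$. Subconnections and horizontal maps extend from the generic point to any smooth open set on which the connections are nonsingular, so (a) holds over $\mathsf Z^\circ$. ∎

**2.4.3.** *Proof of (b).* Let $\rho_s$ be the monodromy representation of $\nabla(s)$. In the basis $f_j$, the connection is polynomial in $s$, so $\rho_s$ is continuous in $s$.

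Given $s_0$, choose a line $s(\tau)=s_0+\tau s_1$ that contains a generic point. No nonzero polynomial with rational coefficients vanishes on this line. Hence $s(\tau)$ is generic for all but countably many $\tau$.

The fiber $\pi^{-1}(z_0)$ is affine, so it has the homotopy type of a finite complex of dimension at most $r$. Its twisted cohomology in degree $r$ is a cokernel, and commutes with specialization of the coefficients. Thus the $\sigma_{s(\tau)}$ are the fibers of a coherent analytic sheaf on the $\tau$-line, on which $\pi_1(\mathsf Z^\circ)$ acts.

Divide this sheaf by its torsion. Near $\tau=0$ we obtain a vector bundle $\mathcal E$ such that $\mathcal E_\tau=\sigma_{s(\tau)}$ for $\tau\ne0$, while $\mathcal E_0$ is a quotient of $\sigma_{s_0}$.

Choose $\tau_j\to0$, with $\tau_j\ne0$ and $s(\tau_j)$ generic. By (a), there are invariant subspaces
$$
M_j\subset M_j'\subset\mathcal E_{\tau_j},\qquad M'_j/M_j\cong\rho_{s(\tau_j)} .
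$$
Flag varieties are compact, so a subsequence converges to a pair of invariant subspaces $M\subset M'\subset\mathcal E_0$. The character of $M'/M$ is the limit of the characters of $\rho_{s(\tau_j)}$, which is the character of $\rho_{s_0}$. Hence $\rho_{s_0}$ has the same composition factors as a subquotient of $\sigma_{s_0}$.

Both connections are regular, so (b) follows from the Riemann–Hilbert correspondence. ∎

**2.4.4.** *Proof of (c).* For rational $s$, all exponents in (4) are rational. So some power $\Phi_s^q$, with $q$ a positive integer, is an invertible regular function on $\check X$. The equation $t^q=\Phi_s^q$ defines a finite étale cover of $\check X$ over $\mathbb Q$, and $\mathcal H(s)$ is a direct summand of its untwisted relative cohomology.

After shrinking the base, compactify this cover with a relative simple normal crossing boundary. The graded pieces of the weight filtration are subquotients of the cohomology of the closed strata, which are smooth and projective over the base. The Gauss–Manin connections of these strata are semisimple [D2, Sections 3.2 and 4.2]. Thus $\mathcal H(s)$ is of geometric origin, and by (b) so is $\nabla(s)$. ∎

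## 3 Reformulations and examples

### 3.1 Euler integrals and Hodge structures

**3.1.1.** The Poincaré pairing identifies solutions of the quantum differential equation
$$
\partial_\lambda\psi=\lambda*\psi \tag{20}
$$
with flat sections of the dual of $\nabla(s)$. Locally, a flat functional on a subquotient of $\mathcal H(s)$ comes from a flat functional on $\mathcal H(s)$, that is, from a twisted cycle. Lifting the basis $f_j$ to relative forms, we obtain the following from Theorem 1(a).

**Proposition 4.** *For generic $s$, there are relative $r$-forms $\omega_1,\dots,\omega_b$ on $\check X$, rational in $z$, such that every local solution of (20) is given by*
$$
\int_Xf_j\,\psi(z)=\int_{\Gamma(z)}\Phi_s\,\omega_j,\qquad j=1,\dots,b,
$$
*for a flat family of twisted cycles $\Gamma(z)\subset\pi^{-1}(z)$.*

**3.1.2.** An irreducible summand of a polarizable variation of Hodge structure carries a polarizable complex variation [D3, Proposition 1.13]. Also, geometric monodromy preserves a lattice. So Theorem 1(c) has the following consequence.

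**Proposition 5.** *Let $s$ be rational. Each composition factor of $\nabla(s)$ underlies a polarizable complex variation of Hodge structure on a dense open set. In particular, its monodromy preserves a nondegenerate Hermitian form. All eigenvalues of all monodromy operators are algebraic integers.*

### 3.2 Unitary monodromy

**3.2.1.** For a hypergeometric equation, the monodromy is unitary when the exponents interlace [BH]. Here is a counterpart for small parameters.

**Proposition 6.** *Let $s$ be rational. Suppose that the vector field $s$ has finitely many zeros on $X$, and that the product of its tangent weights has the same sign at all of them. Then $\nabla(\tau s)$ has unitary monodromy for all sufficiently small real $\tau\neq0$.*

Tangent weights come in pairs $\rho$ and $-\rho-\hbar$. So the hypothesis holds if the subtorus $\ker\hbar$ has finitely many fixed points and $|\hbar|$ is smaller than the absolute values of the tangent weights.

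**3.2.2.** *Proof.* By homogeneity, $\nabla(\tau s)$ is isomorphic to the connection $d+\tau\Omega$ with fiber $H_s$, where
$$
\Omega=\sum_ic_1(V_i)\,d\log z_i-\hbar\sum_\beta L_\beta\,d\log(1-z^\beta).
$$
By localization and the hypothesis, the Poincaré pairing extends to a definite Hermitian form $\eta$ on $H_s$. The coefficients of $\Omega$ are self-adjoint for $\eta$. The monodromy along a loop $\gamma$ is
$$
1-2\pi i\tau\,\Omega_\gamma+O(\tau^2),\qquad\Omega_\gamma=\frac1{2\pi i}\oint_\gamma\Omega, \tag{21}
$$
and the operators $\Omega_\gamma$ are self-adjoint too.

Split $H_s$ into irreducible modules for the $\Omega_\gamma$. A logarithmic form with zero periods vanishes, so each summand is a subconnection. We work on one summand. By Burnside's theorem and (21), its monodromy is irreducible for small $\tau\ne0$.

For rational $\tau$, Proposition 5 provides an invariant Hermitian form $\eta_\tau$, which we scale to have norm one. Taking limits provides such a form for all small real $\tau\neq0$. By (21), the $\Omega_\gamma$ are self-adjoint for any limit point of $\eta_\tau$ as $\tau\to0$. By Schur's lemma, this limit point is a nonzero real multiple of $\eta$. Hence $\eta_\tau$ is definite for small $\tau$. ∎

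### 3.3 Example: Hilbert schemes of points

**3.3.1.** Take one vertex and one loop, with $v=n$ and $w=1$, so that $X=\operatorname{Hilb}(\mathbb C^2,n)$. Set the framing parameter to zero. The weights of $N$ are $x_k$ and $x_k-x_l+t_1$, and $\hbar=-t_1-t_2$.

The family (3) has coordinates $y_k$, $y'_{kl}$ and $y''_{kl}$, with $k\ne l$, subject to
$$
z\,y_k\prod_{l\ne k}\frac{y'_{kl}\,y''_{kl}}{y'_{lk}\,y''_{lk}}=1,\qquad k=1,\dots,n .
$$
Its fibers have dimension $2n(n-1)$. Up to the factor that depends on $z$ alone,
$$
\Phi=\prod_k\Big(\frac{1-y_k}{y_k}\Big)^{t_1+t_2}\ \prod_{k\ne l}(y'_{kl})^{-t_2}\Big(\frac{1-y'_{kl}}{1-y''_{kl}}\Big)^{t_1+t_2}.
$$
For rational $t_1$ and $t_2$, every composition factor of the quantum connection of the Hilbert scheme occurs in the cohomology of a cyclic cover of this family.

**3.3.2.** A box of a partition, with arm $a$ and leg $l$, contributes the tangent weights
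$$
(l+1)t_1-at_2\qquad\text{and}\qquad-lt_1+(a+1)t_2 .
$$
They have opposite signs whenever $t_1t_2<0$, so Proposition 6 applies along every rational ray in that region. For this example, an invariant sesquilinear form was found by other means in [OP].

## Appendix: localization formulas

We prove Lemma 1.

*Part (i).* Fix a point of $R$. At a vertex of dimension $v$, the moment map equation reads $PQ=C$. Here $Q:\mathbb C^v\to\mathbb C^m$ and $P:\mathbb C^m\to\mathbb C^v$ are the new framing maps, and $C$ is fixed.

The solutions with $\operatorname{rk}Q=k$ have dimension at most
$$
k(m+v-k)+v(m-k)=vm+k(m-k).
$$
Since $m\ge2v$ by (10), this is strictly largest at $k=v$, where it is the expected dimension. So $(\mu')^{-1}(0)$ is a complete intersection, and the locus where all the $Q$ are injective is dense in it. That locus is an affine bundle over a smooth irreducible base. This proves (i).

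*Part (ii).* Let $\mathfrak g=\operatorname{Lie}G$, and let $\mathfrak m$ be the target of the moment map. The weights of $\mathfrak m$ are the $-\alpha-\hbar$, together with $n$ copies of $-\hbar$. The tangent complex of the quotient stack has class
$$
\mathbb T=R'-\mathfrak g-\mathfrak m .
$$

For a cocharacter $d$, let the subscript $\ge0$ denote the span of the weights with $\rho(d)\ge0$. Let $P_d$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}$. The locus $F_d$, with its virtual class, is the zero locus of the section $\mu'$ of $\mathfrak m_{\ge0}$ on the smooth variety
$$
\big(R'_{\ge0}\cap R'_{\rm stable}\big)\big/P_d,
$$
see [Ok, Section 7.2] and [We].

Let $\rho$ be a weight of $\mathbb T$, and let $k=\rho(d)$. It contributes the cohomology of $\mathcal O_{\mathbb P^1}(k[0])$ to the virtual tangent space. For $k\ge0$, this consists of the weights $\rho+j\epsilon$ with $0\le j\le k$. For $k<0$, it is minus the weights $\rho+j\epsilon$ with $k<j<0$. So the moving part has rank $k$ in the first case and $k+1$ in the second.

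A pair $\rho,\,-\rho-\hbar$ with $\rho(d)\neq0$ therefore contributes $1$ to the rank of $N^{\rm vir}$. For $d\ne0$, the new framing supplies at least $m$ such pairs, and $\mathfrak g\oplus\mathfrak m$ subtracts at most $\dim G$ of them. Thus $F_d$ contributes $O(\epsilon^{\deg f+\dim G-m})$ to $V'_f$. Together with (10), this proves (ii).

*Part (iii).* Put $\epsilon=1$, and push the contribution of $F_d$ forward to $Y'=R'/\!/_\theta\,G$, through the flag bundle $R'_{\rm stable}/P_d$. The inclusion into the flag bundle produces the factor $e(\mathfrak m_{\ge0})\,e(R'/R'_{\ge0})$. The projection to $Y'$ divides by $e(\mathfrak g/\mathfrak g_{\ge0})$ and sums over the Weyl orbit of $d$.

These Euler classes supply exactly the factors with $j=0$ in
$$
e(\mathfrak m)\sum_{d'\in W_Gd}f(x+d')\prod_{\rho\in\mathbb T}\frac1{(\rho+1)_{\rho(d')}}, \tag{A.1}
$$
where the weights of $\mathfrak g$ and $\mathfrak m$ are counted with multiplicity $-1$. Hence (A.1) is the pushforward. The identity
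$$
\frac1{(\rho+1)_k\,(1-\rho-\hbar)_{-k}}=(-1)^k\frac{(\rho+\hbar)_k}{(\rho+1)_k}
$$
turns the product in (A.1) into the expression (8) for $N'$. The resulting sign cancels the sign in the definition of $V'_f$. The weights of $N'/N$ are the $x_{i,k}-u$, each with multiplicity $m$, and they give the last product in (iii).

The subvarieties $X'$ and $Y$ of $Y'$ meet transversally in $X$. So $\int_Xg\,V'_f|_X$ is computed by restricting the expressions (A.1) to $Y$, multiplying by $g$, and integrating. We have
$$
e(\mathfrak m)=(-\hbar)^n\prod_\alpha(\alpha+\hbar),
$$
and it remains to apply Martin's formula [Ma]:
$$
\int_Y\gamma=\frac1{|W_G|}\int_{Y^{\rm ab}}\gamma\prod_\alpha\alpha .
$$
Its proof embeds the full flag bundle of $Y$ in $Y^{\rm ab}$, as the zero locus of the off-diagonal part of the real moment map. This embedding and the projection to $Y$ are proper, and are equivariant for the compact form of $\mathsf T$. So the formula holds for integrals defined by localization, compare [HP]. This proves (iii). ∎
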